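\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ve}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Wellposedness by Brownian noise for the MHD equations without resistivity or without viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the incompressible MHD equations with only one of their two dissipation terms, in a uniform magnetic field which is a white noise in time. This noise transports the two Els\"asser fields in opposite directions and does not change the energy balance. In two dimensions, one scalar Brownian motion of arbitrarily small intensity gives global smooth solutions, with probability one, for all smooth data. If the noise is nondegenerate, the problem is wellposed in the energy space: weak solutions are unique and stable, become smooth instantly, and decay exponentially. Without noise, uniqueness fails in this class for the inviscid system. In three dimensions we obtain global weak solutions, uniqueness and continuation under the Ladyzhenskaya-Prodi-Serrin condition, and an explicit bound on the probability of blow-up.
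\end{abstract}

\section{Introduction}

This paper shows that a transport noise which is constant in space can regularize a nonlinear system of fluid dynamics. The Cauchy problem is the following: given $(u_0,b_0)$, find a velocity $u$, a magnetic field $b$ and a pressure $\pi$ such that
\begin{equation}\label{MHD}
\left\{
\begin{aligned}
&du+(u\cdot\nabla u-b\cdot\nabla b+\nabla\pi)\,dt=\nu\Delta u\,dt+\sum_{k}\sigma_k\cdot\nabla b\circ dB^k_t,\\
&db+(u\cdot\nabla b-b\cdot\nabla u)\,dt=\eta\Delta b\,dt+\sum_{k}\sigma_k\cdot\nabla u\circ dB^k_t,\\
&\dive u=\dive b=0,\qquad (u,b)|_{t=0}=(u_0,b_0).
\end{aligned}\right.
\end{equation}
Here $x\in\T^d=\R^d/(2\pi\mathbb Z)^d$ with $d=2$ or $3$, and $u,b$ have zero mean. The vectors $\sigma_1,\dots,\sigma_\ell\in\R^d$ are constant, $(B^1,\dots,B^\ell)$ is a standard Brownian motion on a stochastic basis satisfying the usual conditions, and $\circ$ denotes Stratonovich integration. About the viscosity $\nu\geq0$ and the resistivity $\eta\ge0$ we assume only that
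$$\kappa:=\max\{\nu,\eta\}>0.$$
The cases of interest are $\eta=0$ and $\nu=0$. We denote by $\lambda$ and $\mu$ the smallest and the largest eigenvalue of $\sum_k\sigma_k\otimes\sigma_k$. Thus $\mu>0$ means that there is some noise, and $\lambda>0$ that it is nondegenerate.

\medskip
For linear transport equations the effect of a constant noise is well understood. Flandoli, Gubinelli and Priola \cite{FGP} found that it restores uniqueness for H\"older drifts. Neves and Olivera \cite{NO}, using the flow of Krylov and R\"ockner \cite{KR}, treated divergence-free drifts under the strict Ladyzhenskaya-Prodi-Serrin condition. The critical case, which they asked about, was studied in \cite{BFGM,RZ}.

The motivation given in \cite{NO} is fluid dynamics, and there one meets an obstacle already noticed in \cite{FGP}: if all the unknowns are transported by the same constant noise, a translation removes it. Later work on fluids has therefore turned to noises with spatial structure. A strong noise acting on high modes prevents blow-up with high probability. This was shown by Flandoli and Luo \cite{FL} for the vorticity equation, by Luo \cite{Luo} for viscous resistive MHD, and by Agresti \cite{Ag} for the Navier-Stokes equations; see also \cite{JR}. Coghi and Maurelli \cite{CM} obtained uniqueness for the planar Euler equations with unbounded vorticity from a rough Kraichnan noise. In a different direction, superlinear noises which alter the energy balance can prevent blow-up, see \cite{BMX}.

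\medskip
System \eqref{MHD} keeps the constant noise of \cite{FGP,NO} and avoids the obstacle. Formally it is the MHD system for the total field $b+\sum_k\sigma_k\dot B^k_t$, whose uniform part is maintained by an external source. The Els\"asser fields $z^\pm=u\pm b$ satisfy
\begin{equation}\label{ELS}
dz^\pm+(z^\mp\cdot\nabla z^\pm+\nabla\pi)\,dt=(\nu\Delta u\pm\eta\Delta b)\,dt\pm\sum_k\sigma_k\cdot\nabla z^\pm\circ dB^k_t .
\end{equation}
They are transported in opposite directions, so no change of frame removes the noise. The noise does no work: with $U=(u,b)$ and $\|\cdot\|$ the $L^2$ norm, smooth solutions satisfy almost surely
\begin{equation}\label{EN}
\|U_t\|^2+2\int_0^t\big(\nu\|\nabla u\|^2+\eta\|\nabla b\|^2\big)\,ds=\|U_0\|^2 .
\end{equation}

\medskip
Let us recall the deterministic theory in two dimensions. If both $\nu$ and $\eta$ are positive, solutions are global and smooth \cite{ST}. If one of them vanishes, global regularity for large data is a long-standing problem, see \cite{CW,FMRR}. The global results known to us require small data or data near particular equilibria, see \cite{LXZ,WZ} and, recently, \cite{CHZ,JXY}. Moreover, for $\nu=0$ the system contains the Euler equations, and weak solutions of finite energy are not unique (Remark \ref{wild}).

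\medskip
Our main results concern $d=2$. They hold with probability one, for data of any size and noise of any intensity.
\begin{itemize}
\item If $\mu>0$, every smooth datum has a global smooth solution (Theorem \ref{global}). One scalar Brownian motion is enough.
\item If $\lambda>0$, every datum in $L^2$ has exactly one weak solution in the class given by \eqref{EN}, with no derivative assumed on the undamped field (Theorems \ref{uni} and \ref{well}). This solution is smooth in space for $t>0$ and decays exponentially in every Sobolev norm. It is stable, uniformly in time, with respect to the datum and to the vanishing diffusion coefficient (Theorem \ref{stab}).
\end{itemize}
For $d=3$ and $\lambda>0$ we construct global weak solutions. We prove uniqueness and continuation under the Ladyzhenskaya-Prodi-Serrin condition
\begin{equation}\label{LPS}
U\in L^q_{\loc}([0,\infty);L^p(\T^d)),\qquad d<p\le\infty,\qquad \frac dp+\frac2q=1,
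\end{equation}
and we show that the probability of blow-up is $O(\sigma^{-2})$ for an isotropic noise of intensity $\sigma$ (Theorem \ref{three}).

\medskip
The mechanism is as follows. On average, the noise exchanges energy between $u$ and $b$ at frequency $\xi$ at a rate proportional to $\sum_k(\sigma_k\cdot\xi)^2$. This is the order of the Laplacian, so the damped field drains the other one at every scale. To see this, we give the undamped field a slightly larger weight in the norm. In the new norm the system is parabolic (Lemma \ref{coer}), and no scaling limit is involved.

Several ideas come from elsewhere. That skew-symmetric noise redistributes damping goes back, in finite dimensions, to Arnold, Crauel and Wihstutz \cite{ACW}. Correcting the energy to reveal hidden dissipation is the method of Shizuta and Kawashima \cite{SK} and of hypocoercivity \cite{Vi}. The opposite propagation of $z^\pm$ along a constant field was exploited by Bardos, Sulem and Sulem \cite{BSS}, and irregular modulation of a linear dispersive term by Chouk and Gubinelli \cite{CG}. Our anisotropic estimates follow the technique of Cao and Wu \cite{CW}. The corrector in Theorem \ref{three} is an instance of the perturbed test function method \cite{PSV}.

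\medskip
The remainder of this section gives the definition of solution and the existence results. Section \ref{UNIQ} contains the weighted estimate and the uniqueness theorem. Global regularity is proved in Section \ref{REG}. Section \ref{STAB} treats stability and completes the wellposedness in the energy space. Section \ref{FIN} discusses the hypotheses, an extension, and open questions.

\subsection{Existence of solutions}

Let $\Lambda=(-\Delta)^{1/2}$. We write $H^s$ for the Sobolev space of divergence-free fields of zero mean, or of pairs of such fields. Its scalar product is $\la f,g\ra_s=\la\Lambda^sf,\Lambda^sg\ra$ and its norm is $\|\cdot\|_s$, which increases with $s$. The index $0$ is omitted, and $H^\infty=\bigcap_sH^s$. Let $P$ be the Leray projection, $\Pi_n$ the projection onto frequencies $|\xi|\le n$, and $D_k=\sigma_k\cdot\nabla$. Set
$$AU=(\nu\Delta u,\eta\Delta b),\qquad S_kU=(D_kb,D_ku),$$
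$$N(U,U')=\big(P(u\cdot\nabla u'-b\cdot\nabla b'),\,P(u\cdot\nabla b'-b\cdot\nabla u')\big),\qquad N(U)=N(U,U).$$
The It\^o form of \eqref{MHD} is
\begin{equation}\label{ITO}
dU=\Big(AU+\frac12\sum_kS_k^2U-N(U)\Big)dt+\sum_kS_kU\,dB^k .
\end{equation}
Each $S_k$ is skew-symmetric in every $H^s$. Integration by parts gives
\begin{equation}\label{NN}
\la N(U,Z),Z\ra=0,\qquad|\la N(U,U'),\Phi\ra|\le C\int|U||U'||\nabla\Phi|\,dx .
\end{equation}
In particular $N$ is continuous from $H^0\times H^0$ to $H^{-3}$.

\medskip
\emph{Throughout, $v$ denotes one of the fields $u,b$ whose diffusion coefficient is $\kappa$. The other field is $w$, and its diffusion coefficient is $\beta\in[0,\kappa]$.} Constants may depend on $\kappa$ and on the $\sigma_k$ unless stated otherwise, but never on $\beta$. Initial data are deterministic.

\begin{definition}\label{def}
A finite energy solution of \eqref{MHD} with datum $U_0\in H^0$ is an adapted process $U$ such that, almost surely, $t\mapsto U_t$ is weakly continuous from $[0,\infty)$ to $H^0$, $v\in L^2_{\loc}([0,\infty);H^1)$, and the integral form of \eqref{ITO} holds in $H^{-3}$ for all $t$.
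\end{definition}

No energy inequality or moment bound is required. We use It\^o's formula in the following form, which is \cite[Theorem 4.2.5]{LR} after stopping. Suppose that $dZ=F\,dt+\sum_kG_k\,dB^k$, that $Z_0\in H^0$, and that almost surely $Z\in L^2_\loc H^s$, $F\in L^2_\loc H^{-s}$ and $G_k\in L^2_\loc H^0$, where $s\geq0$. Then $Z$ is continuous in $H^0$ and
\begin{equation}\label{IF}
d\|Z\|^2=\Big(2\la F,Z\ra+\sum_k\|G_k\|^2\Big)dt+2\sum_k\la G_k,Z\ra\,dB^k .
\end{equation}

Let $J$ be a bounded real function of $\Lambda$ such that \eqref{IF} applies to $Jv$. Writing $N_v$ for the $v$ component of $N(U)$, we get
$$
\begin{aligned}
d\|Jv\|^2={}&\Big(\sum_k\big(\|D_kJw\|^2-\|D_kJv\|^2\big)-2\kappa\|Jv\|_1^2-2\la N_v,J^2v\ra\Big)dt\\
&-2\sum_k\la w,D_kJ^2v\ra\,dB^k .
\end{aligned}
$$
Let $\rho$ be a bounded stopping time up to which $\|U_t\|$ and $\int_0^t\|v\|_1^2$ are bounded by a constant. The stopped stochastic integral is then a martingale, and therefore
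\begin{equation}\label{HID}
\lambda\,\E\int_0^\rho\|JU\|_1^2\,dt\le\E\|Jv_\rho\|^2+C\,\E\int_0^\rho\Big(\|Jv\|_1^2+\int|U|^2|\nabla J^2v|\,dx\Big)dt .
\end{equation}

\begin{lemma}\label{weak}
Let $d\in\{2,3\}$, $\lambda>0$ and $U_0\in H^0$. On some stochastic basis there is a finite energy solution which satisfies \eqref{EN} with $\le$ in place of $=$.
\end{lemma}

\begin{proof}
1. Let $U^n$ solve \eqref{ITO} with $\Pi_nN$ in place of $N$ and with datum $\Pi_nU_0$. This finite dimensional system satisfies \eqref{EN}, so its solution is global. It also satisfies \eqref{HID}, which we use with $J=\Lambda^{-1/2}$ and $\rho=T$. By Sobolev's inequality,
$$\int|U^n|^2|\nabla\Lambda^{-1}v^n|\le\|U^n\|\,\|U^n\|_{L^3}\|\nabla\Lambda^{-1}v^n\|_{L^6}\le C\|U_0\|\,\|U^n\|_{1/2}\|v^n\|_1 .$$
Young's inequality and \eqref{EN} now bound $\E\int_0^T\|U^n\|_{1/2}^2\,dt$ uniformly in $n$.

\medskip
2. The drift and diffusion coefficients of $U^n$ are bounded in $H^{-3}$ by a constant. Hence $\E\|U^n_t-U^n_s\|_{-3}^4\le C_T|t-s|^2$ on $[0,T]$. It follows that $U^n$ is bounded in probability in
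$$L^\infty(0,T;H^0)\cap C^{1/8}([0,T];H^{-3})\cap L^2(0,T;H^{1/2}).$$
By Ascoli's theorem and interpolation, this space embeds compactly in $C([0,T];H^{-3})\cap L^2(0,T;H^0)$. The theorems of Prokhorov and Skorokhod give copies of a subsequence of $(U^n,B)$ which converge almost surely, the first component in the latter space for every $T$. Then $\Pi_nN(U^n)\to N(U)$ in $L^1(0,T;H^{-3})$. All other terms are linear, and the limit solves \eqref{ITO} by the usual identification of the martingale part, as in \cite{FG}. The energy inequality follows by lower semicontinuity. Being bounded in $H^0$ and continuous in $H^{-3}$, the limit is weakly continuous in $H^0$.
\end{proof}

\begin{lemma}\label{local}
Let $U_0\in H^\infty$. There are a stopping time $\tau>0$ and a unique solution of \eqref{ITO} on $[0,\tau)$ with paths continuous in every $H^m$, such that $\sup_{t<\tau}\|U_t\|_3=\infty$ on $\{\tau<\infty\}$. This solution is adapted to the Brownian filtration and satisfies \eqref{EN}.
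\end{lemma}

\begin{proof}
The cancellation in \eqref{NN} and the classical product and commutator inequalities \cite[Chapter 3]{MB} give, for integers $m\ge3$,
$$|\la N(U),U\ra_m|\le C_m\|U\|_3\|U\|_m^2,\qquad|\la N(U,Z),Z\ra_3|\le C\|U\|_3\|Z\|_3^2,$$
and $\|N(Z,U)\|_m\le C_m\|Z\|_m\|U\|_{m+1}$. In the Galerkin system, multiply the nonlinearity by $\chi(\|U^n\|_3)$, where $0\le\chi\le1$ is Lipschitz, equals $1$ on $[0,R]$ and vanishes beyond $R+1$. The noise does not contribute to the evolution of Sobolev norms, so $\|U^n_t\|_m\le e^{C_m(R+1)t}\|U_0\|_m$. For $l\ge n$, the difference $Z=U^n-U^l$ then satisfies
$$\frac d{dt}\|Z\|_3^2\le C\big(\|Z\|_3^2+n^{-2}\big)\quad\text{on }[0,T],$$
with a deterministic constant depending on $R$, $T$ and $U_0$. By interpolation, $U^n$ converges in $C([0,T];H^m)$ for every $m$, uniformly on $\Omega$. The limit solves \eqref{ITO} up to $\tau_R=\inf\{t:\|U_t\|_3\ge R\}$. The difference of two smooth solutions satisfies $\frac d{dt}\|Z\|^2\le C\|U\|_3\|Z\|^2$, so they agree while both exist. We may therefore let $R\to\infty$ and set $\tau=\lim\tau_R$.
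\end{proof}

\section{Uniqueness}\label{UNIQ}

From now on $\mu>0$. Put
$$\ve=\min\Big\{\frac12,\frac\kappa{4\mu}\Big\},\qquad c_0=\min\Big\{\frac\kappa2,\,2\ve\lambda\Big\}.$$
For a pair $Z$ with components $Z_v$ and $Z_w$, let $GZ$ be the pair with components $(1-\ve)Z_v$ and $(1+\ve)Z_w$. We work with the norms
$$[Z]_m^2=\la GZ,Z\ra_m,\qquad\tfrac12\|Z\|_m^2\le[Z]_m^2\le\tfrac32\|Z\|_m^2 .$$
The letter $M$ denotes a continuous local martingale starting at zero, which may change from line to line.

\begin{lemma}\label{coer}
Suppose that $Z_0\in H^m$, that almost surely $Z\in L^2_\loc H^{m+1}$ and $F\in L^2_\loc H^{m-1}$, and that
$$dZ=\Big(AZ+\frac12\sum_kS_k^2Z-F\Big)dt+\sum_kS_kZ\,dB^k .$$
Then
$$d[Z]_m^2\le-\Big(\frac\kappa2\|Z_v\|_{m+1}^2+2\ve\sum_k\|D_kZ_w\|_m^2\Big)dt-2\la F,GZ\ra_m\,dt+dM .$$
The expression in parentheses is at least $c_0\|Z\|_{m+1}^2$.
\end{lemma}

\begin{proof}
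Apply \eqref{IF} to $\Lambda^mZ_v$ and to $\Lambda^mZ_w$. The It\^o correction and the quadratic variation together contribute
\begin{equation}\label{EXC}
\mathcal X=\sum_k\big(\|D_kZ_w\|_m^2-\|D_kZ_v\|_m^2\big)
\end{equation}
to the drift of $\|Z_v\|_m^2$, and $-\mathcal X$ to that of $\|Z_w\|_m^2$. Their contribution to the drift of $[Z]_m^2$ is therefore
$$-2\ve\mathcal X\le-2\ve\sum_k\|D_kZ_w\|_m^2+2\ve\mu\|Z_v\|_{m+1}^2 .$$
The operator $A$ contributes at most $-2\kappa(1-\ve)\|Z_v\|_{m+1}^2\le-\kappa\|Z_v\|_{m+1}^2$. Since $2\ve\mu\le\kappa/2$, the result follows.
\end{proof}

We combine this estimate with a standard stochastic form of Gronwall's lemma. In it, $\rho$ is a constant in $(0,\infty]$, or the minimum of such a constant and the time $\tau$ of Lemma \ref{local}.

\begin{lemma}\label{gron}
Let $X\ge0$ be a continuous semimartingale on $[0,\rho)$ with deterministic $X_0$. Suppose that $dX\le(aX+f-Y)\,dt+dM$, where $a,f,Y\ge0$ are progressively measurable and locally integrable. Then, for all $K,L>0$,
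$$\PP\Big(\int_0^\rho a\,dt\le L,\ \ \sup_{t<\rho}X_t+\int_0^\rho Y\,dt>2Ke^L\Big)\le\frac1K\Big(X_0+\E\int_0^\rho f\,dt\Big).$$
\end{lemma}

\begin{proof}
Let $\phi_t=\exp(-\int_0^ta)$. Then
$$0\le\Xi_t:=\phi_tX_t+\int_0^t\phi Y\,ds\le X_0+\int_0^tf\,ds+\int_0^t\phi\,dM .$$
Stop when $\Xi$ first exceeds $K$, localize, and take expectations. This bounds $\PP(\sup\Xi>K)$ by the right-hand side of the claim. If $\sup\Xi\le K$ and $\int_0^\rho a\le L$, both $\sup X$ and $\int_0^\rho Y$ are at most $Ke^L$.
\end{proof}

For $p,q$ as in \eqref{LPS}, set $\theta=d/p$ and $1/r=1/2-1/p$, so that $q=2/(1-\theta)$. The inequalities of H\"older and Gagliardo-Nirenberg give, for $g$ of zero mean,
\begin{equation}\label{GN}
\|g\|_{L^r}\le C\|g\|^{1-\theta}\|\nabla g\|^\theta,\qquad\|fg\|\le C\|f\|_{L^p}\|g\|^{1-\theta}\|\nabla g\|^\theta .
\end{equation}

Lemma \ref{coer} requires a derivative of $w$, which Definition \ref{def} does not provide. We now show that every weak solution has one. The reason is that $\nabla w$ appears in the quadratic variation of $v$.

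\begin{proposition}\label{hidden}
Let $\lambda>0$ and let $U$ be a finite energy solution. If $d=3$, assume also that \eqref{LPS} holds almost surely. Then, almost surely,
$$U\in C([0,\infty);H^0)\cap L^2_\loc H^1,\qquad N(U)\in L^2_\loc H^{-1},$$
and \eqref{EN} holds. If $d=2$, then \eqref{LPS} holds with $p=q=4$, and
\begin{equation}\label{GRAD}
\E\int_0^\infty\big(\|U\|_1^2+\|U\|_{L^4}^4\big)\,dt\le C\big(\|U_0\|^2+\|U_0\|^6\big).
\end{equation}
\end{proposition}

\begin{proof}
1. Take $J=(1+n^{-2}\Lambda^2)^{-1/2}$. Then $Jv\in L^2_\loc H^2$, its drift is in $L^2_\loc H^{-2}$, and $JD_kw\in L^2_\loc H^0$. Hence \eqref{IF} applies and \eqref{HID} holds. Fix $T>0$ and $R\ge\|U_0\|$. Let $\rho$ be the minimum of $T$ and the infimum of the times at which one of
$$\|U_t\|^2,\qquad2\kappa\int_0^t\|v\|_1^2\,ds,\qquad\int_0^t\|U\|_{L^p}^q\,ds$$
exceeds $R^2$. The third quantity is included only if $d=3$. By weak continuity $\|U\|\le R$ on $[0,\rho]$. Almost surely, $\rho=T$ for all large $R$.

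\medskip
2. Write $U^\flat=\Pi_nU$, $U^\sharp=U-U^\flat$, $g=\|JU\|_1$ and $h=\nabla J^2v$. Plancherel's identity gives
$$\|U^\flat\|_1\le\sqrt2\,g,\qquad n\|U^\sharp\|\le\sqrt2\,g,\qquad\|h\|\le\|v\|_1,\qquad\|\nabla h\|\le n\|v\|_1 .$$
If $d=2$, then $\sum_\xi(1+|\xi|^2/n^2)^{-2}\le Cn^2$, and so $\|h\|_{L^\infty}\le Cn\|v\|_1$. With Ladyzhenskaya's inequality $\|f\|_{L^4}^2\le C\|f\|\|f\|_1$ we obtain
$$\int|U|^2|h|\le2\|U^\flat\|_{L^4}^2\|h\|+2\|U^\sharp\|^2\|h\|_{L^\infty}\le C\|U\|\,g\,\|v\|_1 .$$
If $d=3$, we use \eqref{GN} and $\|U^\sharp\|\le C\|U\|^{1-\theta}(g/n)^\theta$ to get
$$\int|U|^2|h|\le\|U\|_{L^p}\big(\|U^\flat\|_{L^r}\|h\|+\|U^\sharp\|\|h\|_{L^r}\big)\le C\|U\|_{L^p}\|U\|^{1-\theta}g^\theta\|v\|_1 .$$
Here $\frac1q+\frac\theta2+\frac12=1$. In both cases we insert the bound in \eqref{HID} and use Young's inequality to absorb $\E\int_0^\rho g^2$, which is finite because $g\le nR$. The resulting bound does not depend on $n$. By monotone convergence $\E\int_0^\rho\|U\|_1^2<\infty$, and for $d=2$
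\begin{equation}\label{RR}
\E\int_0^\rho\|U\|_1^2\,dt\le C(R^2+R^4),
\end{equation}
with $C$ independent of $T$.

\medskip
3. Thus $U\in L^2_\loc H^1$ almost surely. For $d=2$, Ladyzhenskaya's inequality gives \eqref{LPS} with $p=q=4$. In both dimensions \eqref{GN} then gives $|U|^2\in L^2_\loc L^2$, so $N(U)\in L^2_\loc H^{-1}$. Now \eqref{IF} applies to $U$ with $s=1$, and yields continuity and \eqref{EN}. Finally, let $d=2$ and take $R=\|U_0\|$. By \eqref{EN} we have $\rho=T$, and \eqref{GRAD} follows from \eqref{RR} as $T\to\infty$.
\end{proof}

\begin{theorem}\label{uni}
Let $\lambda>0$, and let $U,U'$ be finite energy solutions with the same datum, on the same stochastic basis and driven by the same Brownian motion. If $d=2$, they are indistinguishable. The same is true for $d=3$ if both satisfy \eqref{LPS} almost surely.
\end{theorem}

\begin{proof}
By Proposition \ref{hidden}, Lemma \ref{coer} applies to $Z=U-U'$ with $m=0$ and $F=N(Z,U)+N(U',Z)$. From \eqref{NN} and \eqref{GN},
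$$|\la F,GZ\ra|\le C\big(\|U\|_{L^p}+\|U'\|_{L^p}\big)\|Z\|^{1-\theta}\|Z\|_1^{1+\theta}.$$
Young's inequality gives
\begin{equation}\label{DIFF}
d[Z]_0^2\le\Big(a[Z]_0^2-\frac{c_0}2\|Z\|_1^2\Big)dt+dM,\qquad a=C\big(\|U\|_{L^p}^q+\|U'\|_{L^p}^q\big).
\end{equation}
We have $Z_0=0$ and $\int_0^Ta<\infty$ almost surely. Apply Lemma \ref{gron} with $\rho=T$, let $K\to0$, and then let $L\to\infty$.
\end{proof}

\begin{remark}\label{wild}
Without noise this theorem is false for $d=2$ and $\nu=0$. Wiedemann \cite{Wi} proved that every $u_0\in H^0$ is the datum of infinitely many global weak solutions $u$ of the Euler equations which are weakly continuous in $H^0$. Each pair $(u,0)$ satisfies Definition \ref{def} when all $\sigma_k$ vanish.
\end{remark}

\section{Regularity}\label{REG}

In this section $U_0\in H^\infty$, and $(U,\tau)$ is the solution given by Lemma \ref{local}. The first theorem allows degenerate noise, so that $w$ may gain a derivative in one direction only.

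\begin{theorem}\label{global}
If $d=2$ and $\mu>0$, then $\tau=\infty$ almost surely.
\end{theorem}

\begin{proof}
1. Rotate the coordinates, and with them the lattice of periods, so that some nonzero $\sigma_k$ is parallel to the first axis. For integers $m\ge0$ put
$$E_m=\|U\|_m,\quad Q_m=\|U\|_m+\|\partial_1U\|_m+\|v\|_{m+1},\quad I_m=\la N(U),GU\ra_m .$$
By Lemma \ref{coer}, there is $c>0$ such that
\begin{equation}\label{AN1}
d[U]_m^2\le\big(-2cQ_m^2+CE_m^2+2|I_m|\big)dt+dM\quad\text{on }[0,\tau).
\end{equation}
Smooth periodic functions satisfy
\begin{equation}\label{AN2}
\|fg\|^2\le C\|f\|\big(\|f\|+\|\partial_1f\|\big)\,\|g\|\big(\|g\|+\|\partial_2g\|\big).
\end{equation}
Indeed, after multiplying by a fixed cutoff equal to $1$ on a period cell, we may work on $\R^2$. There $\iint f^2g^2\le\int\sup_{x_1}f^2\,dx_2\int\sup_{x_2}g^2\,dx_1$. Moreover $\sup_{x_1}f^2\le2\int|f\partial_1f|\,dx_1$, and similarly for $g$.

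By a \emph{factor of order $m$} we mean a partial derivative of order $m$ of a scalar component of $U$. Such a factor satisfies $\|f\|\le E_m$ and $\|f\|+\|\partial_1f\|\le Q_m$. We call it \emph{good} if it comes from a component of $v$ or from $b_2$. Since $\partial_2b_2=-\partial_1b_1$, a good factor also satisfies $\|f\|+\|\partial_2f\|\le Q_m$. Hence, if $f,g$ have orders $l,m$ and one of them is good,
\begin{equation}\label{AN3}
\|fg\|\le C(E_lQ_lE_mQ_m)^{1/2}.
\end{equation}

\medskip
2. We have $I_m=\sum_\alpha\la\partial^\alpha N(U),G\partial^\alpha U\ra$, where $\alpha$ runs over ordered $m$-tuples of indices. The projection $P$ can be dropped from this expression. Expand by Leibniz's rule, and consider first the terms $\la N(U,\partial^\alpha U),G\partial^\alpha U\ra$. The parts containing $u\cdot\nabla$ vanish. With $V=\partial^\alpha v$ and $W=\partial^\alpha w$, what remains is $\pm2\ve\la b\cdot\nabla V,W\ra$, and
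\begin{equation}\label{AN4}
\la b\cdot\nabla V,W\ra=\la\partial_2V,b_2W\ra-\la b_1V,\partial_1W\ra-\int\partial_1b_1\;V\cdot W\,dx .
\end{equation}

For $m=0$ there are no other terms. By \eqref{AN2} and \eqref{AN3},
$$\|b_2w\|\le CE_0Q_0,\qquad\big\||U||v|\big\|\le CE_0Q_0^{1/2}\|v\|_1^{1/2}.$$
Since $\|v\|_1\le Q_0$, this gives
\begin{equation}\label{AN5}
2|I_0|\le CE_0Q_0^{3/2}\|v\|_1^{1/2}\le cQ_0^2+CE_0^4\|v\|_1^2 .
\end{equation}

\medskip
3. For $m\ge1$ we claim that
\begin{equation}\label{AN6}
|I_m|\le C_m\Big(Q_m(E_0Q_0E_mQ_m)^{1/2}+Q_{m-1}E_mQ_m\Big).
\end{equation}
For the terms \eqref{AN4}, this follows by applying \eqref{AN3} to $b_2W$, $b_1V$ and $V\cdot W$.

Each remaining term is a constant multiple of $\int\partial^{\alpha'}\varphi_i\;\partial_i\partial^{\alpha''}\psi\;h\,dx$. Here $\varphi\in\{u,b\}$, $\psi$ is a scalar component of $U$, $h$ is a factor of order $m$, $|\alpha'|\ge1$ and $|\alpha'|+|\alpha''|=m$. If $i=1$, the second factor carries a derivative $\partial_1$. If $i=2$, the first one does, because $\partial_2\varphi_2=-\partial_1\varphi_1$. So the term is a multiple of
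$$\int(\partial_1f)\,g\,h\,dx,$$
where $f,g,h$ are factors of orders $l$, $m-l$, $m$, and $0\le l\le m-1$. There are three cases.

\smallskip
(a) Let $l\ge1$. Then $\|\partial_1f\|\le Q_{m-1}$ and $\|g\|+\|\partial_2g\|\le2E_m$. By \eqref{AN2}, $\|gh\|\le CE_mQ_m$, and the term is at most $CQ_{m-1}E_mQ_m$.

\smallskip
(b) Let $l=0$ and $m\ge2$. Then $\|\partial_1f\|$ and $\|\partial_2\partial_1f\|$ are at most $Q_1\le Q_{m-1}$. By \eqref{AN2}, $\|(\partial_1f)g\|\le CQ_{m-1}Q_m$, and we get the same bound.

\smallskip
(c) Let $m=1$, so that $l=0$. If $g$ or $h$ comes from $v$, then \eqref{AN3} bounds the term by $CQ_0E_1Q_1$. If $f$ comes from $v$, we integrate by parts and bound it by
$$\|\partial_1g\|\|fh\|+\|\partial_1h\|\|fg\|\le CQ_1(E_0Q_0E_1Q_1)^{1/2}.$$
There remain the terms in which all three factors come from $w$. Every term of $I_1$ has a factor coming from $u$, so this happens only when $w=u$. These terms then add up to a multiple of $\int\sum_{i,j,k}\partial_ju_i\,\partial_iu_k\,\partial_ju_k$. The integrand vanishes, since the square of the traceless $2\times2$ matrix $\nabla u$ is a multiple of the identity.

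\smallskip
This proves \eqref{AN6}. By Young's inequality and $E_0\le\|U_0\|$,
\begin{equation}\label{AN7}
2|I_m|\le cQ_m^2+C_m\big(1+\|U_0\|^2\big)Q_{m-1}^2E_m^2,\qquad m\ge1 .
\end{equation}

\medskip
4. Fix $T$ and let $\rho=T\wedge\tau$. By \eqref{AN1} and \eqref{AN5}, Lemma \ref{gron} applies to $X=[U]_0^2$ with
$$a=0,\qquad Y=cQ_0^2,\qquad f=C\big(E_0^2+E_0^4\|v\|_1^2\big).$$
By \eqref{EN}, $\int_0^\rho f$ is bounded by a constant. Hence $\int_0^\rho Q_0^2<\infty$ almost surely.

Suppose now that $\int_0^\rho Q_{m-1}^2<\infty$ almost surely. By \eqref{AN1} and \eqref{AN7}, Lemma \ref{gron} applies to $X=[U]_m^2$ with $f=0$, $Y=cQ_m^2$, and $a$ a constant multiple of $1+Q_{m-1}^2$. Letting $K\to\infty$ and then $L\to\infty$, we find that
$$\sup_{t<\rho}E_m^2+\int_0^\rho Q_m^2\,dt<\infty\quad\text{almost surely}.$$
By induction this holds for $m=3$. Lemma \ref{local} then shows that $\PP(\tau\le T)=0$.
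\end{proof}

For nondegenerate noise we have, in both dimensions, the continuation criterion of the Navier-Stokes equations.

\begin{proposition}\label{serrin}
Let $\lambda>0$ and let $p,q$ be as in \eqref{LPS}. For every integer $m\ge0$,
\begin{equation}\label{HM}
d[U]_m^2\le\Big(C_m\|U\|_{L^p}^q[U]_m^2-\frac{c_0}2\|U\|_{m+1}^2\Big)dt+dM\quad\text{on }[0,\tau).
\end{equation}
Consequently, $\int_0^\tau\|U\|_{L^p}^q\,dt=\infty$ almost surely on $\{\tau<\infty\}$.
\end{proposition}

\begin{proof}
We use the divergence form of $N$, the classical product inequality $\|\nabla^m(U\otimes U)\|\le C_m\|U\|_{L^p}\|\nabla^mU\|_{L^r}$, and \eqref{GN}. They give
$$|\la N(U),GU\ra_m|\le C_m\|U\|_{L^p}\|U\|_m^{1-\theta}\|U\|_{m+1}^{1+\theta}.$$
Lemma \ref{coer} and Young's inequality yield \eqref{HM}. By Lemma \ref{gron} with $m=3$, the norm $\|U\|_3$ is almost surely bounded on $[0,\tau)$ whenever the integral is finite. Lemma \ref{local} completes the proof.
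\end{proof}

In three dimensions the energy does not control \eqref{LPS}. We use instead a second effect of the noise. The nonlinearity in \eqref{ELS} couples only fields which move in opposite directions, and so it oscillates.

\begin{theorem}\label{three}
Let $d=\ell=3$ and $\sigma_k=\sigma e_k$, where $(e_k)$ is the canonical basis and $\sigma\ge\sqrt\kappa$. There is an absolute constant $C$ such that
$$\PP(\tau<\infty)\le\frac{C\,\|U_0\|_3^2}{\kappa\,\sigma^2}.$$
\end{theorem}

\begin{proof}
In this proof all constants are absolute. We have $\lambda=\mu=\sigma^2$, so $\ve=\kappa/(4\sigma^2)\le1/4$ and $c_0=\kappa/2$.

\medskip
1. For divergence-free fields $y,g,h$, define
$$\Gamma(y;g,h)=\tfrac12\la(\Lambda^{-2}y)\cdot\nabla g,h\ra_3+\tfrac12\la(\Lambda^{-2}y)\cdot\nabla h,g\ra_3 .$$
We claim that
\begin{equation}\label{GAM}
|\Gamma(y;g,h)|\le C\|y\|_2\|g\|_j\|h\|_{6-j},\qquad j=2,3 .
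\end{equation}
Let $\xi_0,\xi_1,\xi_2$ be the frequencies of $y,g,h$, with sum zero. Let $s_-$ and $s_+$ be the smaller and the larger of $|\xi_1|,|\xi_2|$. We have $\hat y(\xi_0)\cdot\xi_1=-\hat y(\xi_0)\cdot\xi_2$ and $\big||\xi_1|^6-|\xi_2|^6\big|\le6|\xi_0|s_+^5$. Therefore
$$|\Gamma(y;g,h)|\le C\sum_{\xi_0+\xi_1+\xi_2=0}\frac{s_-s_+^5}{|\xi_0|}\,|\hat y(\xi_0)|\,|\hat g(\xi_1)|\,|\hat h(\xi_2)| .$$
We estimate one factor in $\ell^1$, using $\|\hat f\|_{\ell^1}\le C\|f\|_2$, and the other two in $\ell^2$.

Where $s_+\le2s_-$, the weight is at most $C|\xi_1|^j|\xi_2|^{6-j}$, and we put $\hat y$ in $\ell^1$. Elsewhere $|\xi_0|\ge s_+/2$, so the weight is bounded both by $C|\xi_0|^2s_-s_+^2$ and by $C|\xi_0|s_+^4$. Let $f_-$ be the one of $g,h$ with the lower frequency and $f_+$ the other, and put $f_-$ in $\ell^1$. This gives the two bounds
$$C\|y\|_2\|f_-\|_3\|f_+\|_2\qquad\text{and}\qquad C\|y\|_1\|f_-\|_2\|f_+\|_4 .$$
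We use the second if $j=2$ and $f_-=g$, and the first otherwise. This proves \eqref{GAM}.

Set $\Psi(U)=\frac12\sum_\pm\Gamma(z^\mp;z^\pm,z^\pm)$. By \eqref{GAM}, this cubic functional and its derivative satisfy
\begin{equation}\label{PSI}
|\Psi(U)|\le C\|U\|_3^3,\qquad|\Psi'(U)F|\le C\|U\|_3\|U\|_4\|F\|_2 .
\end{equation}

\medskip
2. The group $e^{sS_k}$ maps $z^\pm$ to $z^\pm(\cdot\pm s\sigma e_k)$. Since $\Gamma$ is invariant under a common translation of its arguments,
$$\Psi(e^{sS_k}U)=\frac12\sum_\pm\Gamma\big(z^\mp(\cdot\mp2s\sigma e_k);z^\pm,z^\pm\big).$$
Using $\Delta\Lambda^{-2}=-1$, we deduce that
$$\frac12\sum_k\frac{d^2}{ds^2}\Big|_{s=0}\Psi(e^{sS_k}U)=-\sigma^2\sum_\pm\la z^\mp\cdot\nabla z^\pm,z^\pm\ra_3=-2\sigma^2\la N(U),U\ra_3 .$$
The left-hand side is the contribution of the noise to the drift of $\Psi(U_t)$ in It\^o's formula. Hence
$$d\Psi(U)=\Big(\Psi'(U)\big(AU-N(U)\big)-2\sigma^2\la N(U),U\ra_3\Big)dt+dM .$$
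Let $X=[U]_3^2-\sigma^{-2}\Psi(U)$. By Lemma \ref{coer},
$$dX\le\Big(-\frac\kappa2\|U\|_4^2-2\la N(U),GU-U\ra_3-\sigma^{-2}\Psi'(U)\big(AU-N(U)\big)\Big)dt+dM .$$
Now $\|N(U)\|_2\le C\|U\|_3\|U\|_4$, $\|AU\|_2\le\kappa\|U\|_4$ and $\|GU-U\|_4=\ve\|U\|_4$. Together with \eqref{PSI}, these give
$$dX\le-\Big(\frac\kappa2-\frac C{\sigma^2}\big(\kappa\|U\|_3+\|U\|_3^2\big)\Big)\|U\|_4^2\,dt+dM .$$

\medskip
3. Take $R=\delta\sigma\sqrt\kappa$, with $\delta$ a small absolute constant. We may assume $\|U_0\|_3<R$, since otherwise the claim is trivial. Let $\tau_R$ be the first time at which $\|U\|_3=R$. Because $\kappa\le\sigma^2$, up to this time the drift above is nonpositive, and
$$\tfrac12\|U\|_3^2\le X\le\tfrac32\|U\|_3^2 .$$
Thus $X_{t\wedge\tau_R}$ is a nonnegative supermartingale, and
$$\PP(\tau<\infty)\le\PP(\tau_R<\infty)\le3\|U_0\|_3^2/R^2,$$
which is the asserted bound.
\end{proof}

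\section{Stability}\label{STAB}

We return to $d=2$ and assume $\lambda>0$. The next estimate compares solutions with different data and different values of the smaller diffusion coefficient. In particular it covers the limit $\eta\to0$ at fixed $\nu>0$, and the limit $\nu\to0$ at fixed $\eta>0$.

\begin{theorem}\label{stab}
Let $U,U'$ be finite energy solutions driven by the same noise, with $\|U_0\|,\|U_0'\|\le R$. Suppose that the same field $v$ has diffusion coefficient $\kappa$ in both systems, and that the other field has coefficients $\beta,\beta'\in[0,\kappa]$. Put $\delta^2=\|U_0-U_0'\|^2+|\beta-\beta'|^2$. Then, for all $K\ge2$,
$$\PP\Big(\sup_{t\ge0}\|U_t-U'_t\|^2+\int_0^\infty\|U-U'\|_1^2\,dt>K\delta^2\Big)\le\frac{C_R}{\log K}.$$
\end{theorem}

\begin{proof}
The equation for $Z=U-U'$ now has the additional term $(\beta-\beta')\Delta w'$ in its $w$ component. Its contribution to the drift of $[Z]_0^2$ is at most
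$$3|\beta-\beta'|\,\|U'\|_1\|Z\|_1\le\frac{c_0}4\|Z\|_1^2+f,\qquad f=C|\beta-\beta'|^2\|U'\|_1^2 .$$
Hence \eqref{DIFF}, with $p=q=4$, becomes
$$d[Z]_0^2\le\Big(a[Z]_0^2+f-\frac{c_0}4\|Z\|_1^2\Big)dt+dM .$$
By \eqref{GRAD}, $\E\int_0^\infty a\le C_R$ and $[Z_0]_0^2+\E\int_0^\infty f\le C_R\delta^2$. The case $\delta=0$ is Theorem \ref{uni}. For $\delta>0$, apply Lemma \ref{gron} with $e^L=\sqrt K$, and with a small fixed multiple of $\sqrt K\delta^2$ in place of its constant $K$. Adding $\PP(\int_0^\infty a>L)\le C_R/L$, we obtain the bound $C_R(K^{-1/2}+1/\log K)$.
\end{proof}

We can now complete the wellposedness in the energy space.

\begin{theorem}\label{well}
Let $d=2$, $\nu+\eta>0$ and $\lambda>0$. For every $U_0\in H^0$, on any stochastic basis, problem \eqref{MHD} has a unique finite energy solution. It is adapted to the Brownian filtration, is continuous in $H^0$, and satisfies \eqref{EN}. With $\gamma=c_0/6$, almost surely and for every integer $m\ge0$,
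\begin{equation}\label{SM}
U\in C((0,\infty);H^m),\qquad\sup_{t>0}\,e^{\gamma t}\,t^m\,\|U_t\|_m^2<\infty .
\end{equation}
\end{theorem}

\begin{proof}
1. By Theorem \ref{global}, each datum $\Pi_nU_0$ has a global smooth solution $U^{(n)}$. By Theorem \ref{stab}, these solutions form a Cauchy sequence in probability in $C_b([0,\infty);H^0)\cap L^2(0,\infty;H^1)$. Every term of \eqref{ITO} passes to the limit in $H^{-3}$. The limit $U$ is therefore a finite energy solution, adapted to the Brownian filtration. Uniqueness is Theorem \ref{uni}, and \eqref{EN} follows from Proposition \ref{hidden}.

\medskip
2. Fix $m$ and consider
$$X^{(n)}_t=e^{\gamma t}\sum_{j=0}^m\frac{(\gamma t)^j}{j!}\,[U^{(n)}_t]_j^2 .$$
Differentiating the weights produces at most
$$e^{\gamma t}\sum_{j=0}^m\frac{(\gamma t)^j}{j!}\,\gamma\big([U^{(n)}]_j^2+[U^{(n)}]_{j+1}^2\big)\le3\gamma\,e^{\gamma t}\sum_{j=0}^m\frac{(\gamma t)^j}{j!}\|U^{(n)}\|_{j+1}^2 .$$
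Since $3\gamma=c_0/2$, this is absorbed by the negative terms in \eqref{HM}. Thus
$$dX^{(n)}\le C_m\|U^{(n)}\|_{L^4}^4X^{(n)}\,dt+dM,\qquad X_0^{(n)}\le\tfrac32\|U_0\|^2 .$$
As in the preceding proof, Lemma \ref{gron} and \eqref{GRAD} give $\PP(\sup_tX_t^{(n)}>K)\le C/\log K$, with $C$ independent of $n$. Along a subsequence, $U^{(n)}\to U$ almost surely in $C_b([0,\infty);H^0)$. By lower semicontinuity of the norms and Fatou's lemma, the same tail bound holds for the limit. This proves the bound in \eqref{SM}. Continuity in $H^m$ for $t>0$ follows by interpolation between continuity in $H^0$ and the bound in $H^{m+1}$.
\end{proof}

\section{Final comments}\label{FIN}

1. Neither $\lambda>0$ nor $\nu+\eta>0$ can be dropped from Theorem \ref{well}. Suppose that all $\sigma_k$ are parallel to the first axis and that $\beta=0$. Then $v=0$, $w=(f(x_2),0)$ is a stationary solution for every $f\in L^2$ of zero mean, and there is no smoothing and no decay. If $\nu=\eta=0$, smooth solutions conserve energy and cannot decay.

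\bigskip
2. The method also applies to planar Hookean viscoelasticity, that is, to the Oldroyd model without relaxation. Let $F^1,F^2$ be the columns of the deformation tensor, divergence-free and with their uniform parts removed. Taking those parts to be white noises gives
$$
\begin{aligned}
&du+\Big(u\cdot\nabla u-\sum_jF^j\cdot\nabla F^j+\nabla\pi\Big)dt=\nu\Delta u\,dt+\sigma\sum_{j,k}\partial_kF^j\circ dB^{jk},\\
&dF^j+(u\cdot\nabla F^j-F^j\cdot\nabla u)\,dt=\sigma\sum_k\partial_ku\circ dB^{jk},
\end{aligned}
$$
with $\nu,\sigma>0$. Put $v=u$ and $w=(F^1,F^2)$. The noise operators are skew-symmetric with constant coefficients, the nonlinearity satisfies \eqref{NN}, and the exchange term \eqref{EXC} equals $\sigma^2(\|Z_w\|_{m+1}^2-2\|Z_v\|_{m+1}^2)$. So the proofs of Lemma \ref{local}, Section \ref{UNIQ} and Proposition \ref{serrin} apply with $\lambda=\sigma^2$ and $\mu=2\sigma^2$. For a smooth solution, the proof of \eqref{RR} works up to each time $T\wedge\tau_R$, with a bound depending only on $\|U_0\|$. Thus $\int_0^\tau\|U\|_{L^4}^4<\infty$, and Proposition \ref{serrin} gives $\tau=\infty$. This replaces Theorem \ref{global} in the proof of Theorem \ref{well}, which therefore holds for this system too.

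\bigskip
3. Our constants degenerate as the noise tends to zero, so we obtain no conclusion about the deterministic regularity problem. In three dimensions we do not know whether the probability in Theorem \ref{three} can be positive.

The planar ideal case $\nu=\eta=0$ with Brownian noise is also not covered. There is then no dissipation to transfer, but the oscillation used in Theorem \ref{three} is still present. The conserved norm $L^\infty_tL^2_x$ lies at the endpoint $(p,q)=(2,\infty)$ of \eqref{LPS}. It would be interesting to know whether Brownian noise alone prevents blow-up in this critical situation.

\end{document}
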